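\documentclass{amsart}
\usepackage{amssymb}

\newcommand{\Z}{{\mathbb Z}}
\newcommand{\hh}{{\mathfrak h}}
\newcommand{\K}{{\mathcal K}}
\newcommand{\F}{{\mathcal F}}
\renewcommand{\Re}{\operatorname{Re}}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}[lemma]{Proposition}

\begin{document}

\title[Rapidly Converging Bound States]{Half-line Schr\"odinger Operators\\ With Rapidly Converging Bound States}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Damanik and Killip proved that half-line Schr\"odinger operators with finitely many bound states have no embedded singular spectrum. We find the exact rate at which infinitely many bound states must converge for this to remain true. Let $\tau_j$ be the $j$th tail of the sum of the square roots of the binding energies. In the discrete case, the spectrum in $[-2,2]$ is purely absolutely continuous if $\log^*(1/\tau_j)-j$ is not bounded above. In the continuum case, where the bound states of both $-\Delta+V$ and $-\Delta-V$ are counted, the condition is $\sum(3+2\sqrt2)^{-j}\log(1/\tau_j)=\infty$. Neither condition can be weakened. We also find the sharp condition that excludes singular continuous spectrum.
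\end{abstract}

\maketitle

\section{Introduction}

This paper concerns the discrete operator
\[
[h_V\psi](n)=\psi(n+1)+\psi(n-1)+V(n)\psi(n)
\]
in $\ell^2(\Z^+)$, $\Z^+=\{1,2,\dots\}$, and the continuum operator
\[
[H_V\psi](x)=-\psi''(x)+V(x)\psi(x)
\]
in $L^2([0,\infty))$, both with the boundary condition $\psi(0)=0$. The potential is real. It is bounded in the first case and locally integrable in the second.

Damanik and Killip \cite{dk} showed that $h_V$ is purely absolutely continuous on $[-2,2]$ if its spectrum outside this interval is finite. Likewise, $H_V$ is purely absolutely continuous on $[0,\infty)$ if both $H_V$ and $H_{-V}$ have finite negative spectrum. We determine how far the finiteness assumption can be relaxed.

We assume throughout that $\sigma_{\rm ess}(h_V)\subseteq[-2,2]$, respectively, that $H_{\pm V}$ are bounded below with essential spectrum in $[0,\infty)$. The bound states are the eigenvalues of $h_V$ outside $[-2,2]$, respectively, the negative eigenvalues of $H_V\oplus H_{-V}$. List their distances to $[-2,2]$ or $[0,\infty)$, with multiplicity, as $\kappa_1^2\ge\kappa_2^2\ge\cdots$, where $\kappa_j\geq0$. A finite list is completed by zeros. Put
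\[
\tau_j=\sum_{i\ge j}\kappa_i .
\]
Let $\log^*t$ be the number of times the logarithm must be applied to $t$ to reach a value $\le1$. We agree that $\log(1/0)=\log^*(1/0)=\infty$. Below, $(t_j)$ always denotes a positive non-increasing sequence tending to zero.

\begin{theorem}\label{T:disc}
{\rm(a)} If $\tau_1<\infty$ and
\[
\sup_j\,\bigl[\log^*(1/\tau_j)-j\bigr]=\infty,
\]
then $h_V$ has purely absolutely continuous spectrum on $[-2,2]$.

{\rm(b)} If $\sup_j[\log^*(1/t_j)-j]<\infty$, there is a potential with $\tau_j\le t_j$ for all $j\ge2$ such that zero is an eigenvalue of $h_V$.
\end{theorem}

Thus the critical rate is the reciprocal of a tower of $j$ exponentials. In the continuum it is only doubly exponential.

\begin{theorem}\label{T:cont}
{\rm(a)} If $\tau_1<\infty$ and
\[
\sum_{j}(3+2\sqrt2)^{-j}\log(1/\tau_j)=\infty,
\]
then $H_V$ and $H_{-V}$ have purely absolutely continuous spectrum on $[0,\infty)$.

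{\rm(b)} If $\sum(3+2\sqrt2)^{-j}\log(1/t_j)<\infty$, there is a bounded potential with $\tau_j\le t_j$ for all $j$ such that $H_V$ has a positive eigenvalue.
\end{theorem}

As far as we know, no condition that permits infinitely many bound states was previously known to exclude singular spectrum for potentials of indefinite sign. Damanik, Killip, and Simon \cite{dks} found a discrete operator with an embedded eigenvalue and exponentially decaying $\kappa_j$, and left open whether there is any limit to the rate. Simon \cite[\S13.5]{opuc} conjectured that $\sum1/\log(1/\kappa_j)<\infty$ suffices for absolute continuity. Remling \cite{rem} disproved this by an example with $\kappa_j\le e^{-cj^2}$. He asked for the fastest possible rate and tentatively suggested that it might be this one. Theorem~\ref{T:disc} answers his question.

The closest positive results are due to Damanik and Remling \cite{dr}, in the continuum. They removed a local assumption on $V$ made in \cite{dk}. They also showed that $\sum\kappa_j^{p}<\infty$, $p<1/2$, confines the singular spectrum to a set of dimension at most $2p$, and that $\tau_1<\infty$ makes $(0,\infty)$ an essential support of the absolutely continuous spectrum. (For the discrete version of the last statement, see \cite{ks}.)

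The tails $\tau_j$ cannot simply be replaced by $\kappa_j$. Indeed, by \cite{dr}, any non-summable non-increasing bound on $\kappa_j$ is compatible with purely singular spectrum, and such a bound can be arbitrarily small along a subsequence. If $\sum\kappa_j^p<\infty$ for some $p<1$, however, then $\kappa_j\le\tau_j\le C\kappa_j^{1-p}$ and the distinction disappears.

The two kinds of singular spectrum have different thresholds.

\begin{theorem}\label{T:sc}
The following hold in both the discrete and the continuum case.

{\rm(a)} If $\tau_1<\infty$ and $\limsup j^{-1}\log\log(1/\tau_j)>0$, there is no singular continuous spectrum.

{\rm(b)} If $\log\log(1/t_j)=o(j)$, there is a bounded potential with $\tau_j\le t_j$ for all $j$ and non-empty singular continuous spectrum.
\end{theorem}

For eigenvalues no summability is needed. Put
\[
A_m=\frac{\sqrt{2m}+1}{\sqrt{2m}-1},\qquad\text{so that}\quad A_1=3+2\sqrt2 .
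\]

\begin{theorem}\label{T:pp}
{\rm(a)} If $H_V$ has $m$ positive eigenvalues, then $\sum A_m^{-j}\log(1/\kappa_j)<\infty$. This also holds, with $m=1$, if zero is an eigenvalue of $H_V$, or if $h_V$ has a non-zero eigenvalue in $[-2,2]$.

{\rm(b)} If zero is an eigenvalue of $h_V$, then $\log^*(1/\kappa_j)\le j+C$.

{\rm(c)} If $\sum A_m^{-j}\log(1/t_j)<\infty$, then any $m$ distinct positive numbers are eigenvalues of an operator $H_V\ge0$ with $V$ bounded and $\tau_j\le t_j$ for all $j$.
\end{theorem}

Theorems~\ref{T:disc}(a) and~\ref{T:cont}(a) follow at once from Theorems~\ref{T:sc}(a) and~\ref{T:pp}(a),(b), because $\kappa_j\le\tau_j$. Theorem~\ref{T:cont}(b) is the case $m=1$ of Theorem~\ref{T:pp}(c).

As in \cite{dk,dr}, we write $V=W'+Q$ and study solutions in terms of $W$. Without bound states, $\int_0^x|W|$ is at most $\frac12\log x+O(1)$. A bound state of size $\kappa_j$ located near $y_j$ allows an additional $\log(\kappa_jy_j)$, and essentially no more. This is made precise in Section~\ref{S:2}. An eigenfunction needs the next such contribution before the previous ones are used up. In Section~\ref{S:3} this gives a recursion for the $y_j$, and with it both thresholds.

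Section~\ref{S:4} excludes singular continuous spectrum. In place of the subordinacy and capacity arguments of \cite{dk}, it uses an energy estimate for the wave equation. The examples are constructed in Sections~\ref{S:5} and~\ref{S:6}.

\section{Estimates for the Potential}\label{S:2}

We identify a sequence $V(n)$ with the measure $\sum V(n)\delta_n$. In both settings we then have the forms
\[
\hh_\pm[\varphi]=\int|\varphi'|^2\pm\int|\varphi|^2V
\]
on compactly supported $H^1$ functions with $\varphi(0)=0$. Let $-\tilde\kappa_j^2$ be the min-max values of $\hh_+\oplus\hh_-$. In the continuum, $\tilde\kappa_j=\kappa_j$.

\begin{lemma}\label{L:comb}
In the discrete case, $\kappa_j\le\tilde\kappa_j$ and $\min\{\tilde\kappa_j,1\}\le\sqrt6\,\kappa_j$.
\end{lemma}

\begin{proof}
The $-\kappa_j^2$ are the min-max values of $(2-h_{-V})\oplus(2-h_V)$. Write $\varphi=\varphi_0+\varphi_1$, where $\varphi_0$ is the linear interpolation of the values $\varphi(n)$. Then $\hh_\pm[\varphi_0]$ is the form of $2-h_{\mp V}$, and
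\[
\tfrac13\sum|\varphi(n)|^2\le\|\varphi_0\|^2\le\sum|\varphi(n)|^2 .
\]
This gives the first claim. Also $\hh_\pm[\varphi]\ge\hh_\pm[\varphi_0]+\pi^2\|\varphi_1\|^2$. Hence for $\kappa\le1$,
\[
\hh_\pm[\varphi]+\kappa^2\|\varphi\|^2\ge\hh_\pm[\varphi_0]+\tfrac16\kappa^2\sum|\varphi(n)|^2,
\]
which gives the second.
\end{proof}

It therefore suffices to prove all our results for $\tilde\kappa_j$, and we drop the tilde. Until the end of Section~\ref{S:4}, constants may depend on $V$ and on the compact set of energies under consideration.

For a bounded interval $I\subset(0,\infty)$, let $\mathcal E(I)$ be the smaller of the Dirichlet ground state energies of $\hh_\pm$ on $I$. The quantity $\mathcal E(I)+|I|^{-2}$ is continuous in the endpoints, decreases strictly as $I$ grows, and is positive if $|I|<1/\kappa_1$. Call $I$ \emph{critical} if it vanishes. By the min-max principle,
\begin{equation}\label{E:minmax}
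\text{$n$ disjoint critical intervals of length $\le\rho$ force }\kappa_n\ge1/\rho .
\end{equation}

Put $y_0=0$ and choose $y_j$ successively so that $I_j=(y_{j-1},y_j)$ is critical. If there is no such $y_j$, put $y_j=\infty$ and stop; then $\hh_\pm\ge0$ on $I_j$. Let $\ell_j=|I_j|$. For each finite $y_j$, $j\ge1$, there is a unique $s_j<\min\{\ell_j,\ell_{j+1}\}$ such that $B_j=(y_j-s_j,y_j+s_j)$ is critical. Put $s_0=\min\{1,\ell_1\}$.

The $B_j$ with indices of equal parity are disjoint. So the $s_j$ are bounded away from zero, and they tend to infinity if there are infinitely many. Define
\[
r(x)=\min_{j\ge0}\max\{|x-y_j|,\,s_j/4\},\qquad D(x)=\int_0^x\frac{dt}{r(t)},\qquad \nu(x)=\#\{j\ge0:y_j\le x\}.
\]
Then $|r'|\le1$ and $r(x)\to\infty$. We cut the half-line into consecutive \emph{blocks}, on each of which $D$ increases by one. On a block $J$, the function $r$ is comparable to $|J|$. The sets $\{x\ge0:|x-y_j|\le s_j/2\}$ will be called \emph{collars}.

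The next lemma is a finite-interval form of the estimates in \cite[\S6]{dk}; see also \cite[\S2]{dr}.

\begin{lemma}\label{L:riccati}
Let $I$ be one of the $I_j$ or $B_j$, let $\varepsilon=1/|I|$, and let $d(x)$ be the distance to $\partial I$. There are functions $\Gamma,\Lambda$ on $I$ such that
\[
V=\Gamma'+2\Gamma\Lambda=(\Gamma+\Lambda)'+(\Gamma+\Lambda)^2-\varepsilon^2,\qquad|\Lambda|\le2/d,
\]
and, for every compact interval $J\subset I$,
\begin{equation}\label{E:riccati}
\int_J d\cdot\Bigl[\Gamma^2+\Bigl(\Lambda-\frac{d'}{2d}\Bigr)^2\Bigr]\le\frac14\int_J\frac1d+5 .
\end{equation}
\end{lemma}

\begin{proof}
By Sturm theory, $-u''\pm Vu=-\varepsilon^2u$ has a positive solution $u_\pm$ on $I$. Define $\Gamma,\Lambda$ by $u_\pm'/u_\pm=\Lambda\pm\Gamma$. The two Riccati equations give the formulae for $V$, as well as
\[
\Lambda'=\varepsilon^2-\Lambda^2-\Gamma^2 .
\]
Since $\Lambda$ does not blow up inside $I$, comparison with $\Lambda'=\varepsilon^2-\Lambda^2$ gives $|\Lambda|\le\varepsilon+1/d\le2/d$. The integrand in \eqref{E:riccati} equals $\varepsilon^2d-(d\Lambda)'+1/(4d)$, and the estimate follows.
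\end{proof}

A decomposition with property (a) below was first obtained in \cite[Theorem~2.1]{dr}. We need, in addition, the exact constants in (b) and (c), and Proposition~\ref{P:count}.

\begin{prop}\label{P:WQ}
We can write $V=W'+Q=F'+F^2+p$, with $W$ and $F$ vanishing near zero and $Q,p\in L^1_{\rm loc}$, so that
\begin{itemize}
\item[(a)] $\int_J(W^2+|Q|)\le C/|J|$ for every block $J$;
\item[(b)] $\int_0^xrW^2\le\frac14D(x)+C\nu(x)$;
\item[(c)] $\int_0^xr\bigl(F-\frac{r'}{2r}\bigr)^2\le\frac12D(x)+C\nu(x)$ and $\int_0^xr|p|\le C\nu(x)$.
\end{itemize}
On the part of $I_j$ outside the collars, $p=-\ell_j^{-2}$.
\end{prop}

\begin{proof}
On $I=I_j$, outside the collars, take $W=\Gamma_I$ and $F=\Gamma_I+\Lambda_I$. There $r=d$, $|Q|\le4|W|/r$, and $p=-\ell_j^{-2}$. So \eqref{E:riccati} gives the required bounds for this region, whose intersection with $[0,x]$ has at most $\nu(x)$ components.

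On the $j$th collar, let $\chi$ equal one for $|x-y_j|\le s_j/4$ and fall linearly to zero at $|x-y_j|=s_j/2$. With $B=B_j$ and $I$ the adjacent interval, put $W=\chi\Gamma_B+(1-\chi)\Gamma_I$, and define $F$ in the same way. Then
\[
Q=2\chi\Gamma_B\Lambda_B+2(1-\chi)\Gamma_I\Lambda_I-\chi'(\Gamma_B-\Gamma_I),
\]
and $p$ is likewise a sum of quadratic terms, terms containing $\chi'$, and a term of size $O(s_j^{-2})$. Where the cutoffs are non-zero, $r$, $d_B$, and $d_I$ are comparable to $s_j$. By Lemma~\ref{L:riccati}, the integral of $W^2+F^2+|Q|+|p|$ over the collar is thus at most $C/s_j$. For $j=0$ we use zero in place of $\Gamma_B$ and $\Lambda_B$, which puts $\chi V$ into $Q$ and $p$.

A block meets at most three collars, and $[0,x]$ meets at most $\nu(x)+1$. The claims follow.
\end{proof}

Since the $s_j$ are bounded below, $\int_0^xr^{-2}\le C\nu(x)$. So (a) implies
\begin{equation}\label{E:nu}
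\int_0^x\bigl(W^2+|Q|+r^{-2}\bigr)\le C\nu(x).
\end{equation}
By \eqref{E:minmax}, $\kappa_jy_j\ge1$. Hence
\[
S_n=\sum_{j=1}^n\log(\kappa_jy_j)
\]
is non-negative and non-decreasing.

\begin{prop}\label{P:count}
If $n\ge0$ and $y_n\le x\le y_n+\ell_{n+1}/2$, then
\[
D(x)\le\log(x-y_n+s_n)+2S_n+C(n+1).
\]
\end{prop}

\begin{proof}
Across $I_j$, the function $D$ increases by $\log(\ell_j/s_{j-1})+\log(\ell_j/s_j)+O(1)$. Therefore
\[
D(x)\le\log(x-y_n+s_n)+2\sum_{j=1}^n\log(\ell_j/s_j)+C(n+1).
\]
Fix $\rho>0$. Consider the intervals $I_i$ with $y_i\le\rho$ and the intervals $B_j$ with $2s_j<\rho<\ell_j$, where $1\le i,j\le n$. They are critical and have length at most $\rho$.

They are also disjoint. For two of the second kind, with $j'<j$, we have $y_j-y_{j'}\ge\ell_j>s_j+s_{j'}$. For one of each kind, $y_j\ge\ell_j>y_i$, so $j>i$ and $B_j$ lies to the right of $y_{j-1}\ge y_i$. In particular, there are at most $n$ intervals.

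By \eqref{E:minmax}, their number is at most $\#\{j\le n:1/\kappa_j\le\rho\}$. That is,
\[
\#\{j\le n:2s_j<\rho<\ell_j\}\le\#\{j\le n:1/\kappa_j\le\rho<y_j\}.
\]
Integration against $d\rho/\rho$ gives $\sum_{j\le n}\log(\ell_j/2s_j)\le S_n$.
\end{proof}

\section{Absence of Eigenvalues}\label{S:3}

In the continuum, put $E(k)=k^2$ and $g=1$ for $k>0$. In the discrete case, put $E(k)=2\cos k$ and $g=k/\sin k$ for $0<k<\pi$. Consider
\begin{equation}\label{E:eq}
-\psi''+gV\psi=k^2\psi .
\end{equation}
In the discrete case, the values of a solution at the integers obey
\[
\psi(n+1)+\psi(n-1)-V(n)\psi(n)=2\cos k\,\psi(n).
\]
As $h_{-V}$ is unitarily equivalent to $-h_V$, we may and do study $h_{-V}$.

For a real solution, define Pr\"ufer variables by
\[
P=Re^{i\theta}=k^{-1}(\psi'-gW\psi)+i\psi .
\]
With $q=gQ-g^2W^2$, we have
\begin{gather}
P'=ikP-gW\overline P+q\psi/k,\label{E:P}\\
(\log R)'=-gW\cos2\theta+\frac q{2k}\sin2\theta,\qquad
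\theta'=k+gW\sin2\theta-\frac qk\sin^2\theta.\label{E:pruefer}
\end{gather}
Unless stated otherwise, $\psi=\psi_k$ is the Dirichlet solution with $P(0,k)=1$. Let $\mu$ be the spectral measure in the variable $k$, normalized so that $f\mapsto\int f(k)\psi_k\,d\mu(k)$ is an isometry from $L^2(d\mu)$ into $L^2$ or $\ell^2$. Thus $\mu(\{k\})=\|\psi_k\|^{-2}$. The letter $K$ denotes a compact interval of values of $k$.

We often use that if $\Phi'=\omega+h$ with $\omega\ne0$ constant, then integration by parts gives
\begin{equation}\label{E:osc}
\Bigl|\int fe^{i\Phi}\Bigr|\le\frac1{|\omega|}\Bigl(2\sup|f|+\int|f'|+\int|fh|\Bigr)
\end{equation}
on any interval. The same holds for sums, with $|e^{i\omega}-1|$ in place of $|\omega|$.

\begin{lemma}\label{L:local}
If $E(k)$ is an eigenvalue, then $R(\cdot,k)\in L^2$. For all $x\ge0$ and all intervals $O\subseteq K$,
\begin{equation}\label{E:local}
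\int_OR(x,k)^2\,d\mu(k)\le C\bigl(|O|+1/r(x)\bigr).
\end{equation}
\end{lemma}

\begin{proof}
Let $\varepsilon$ be small and let $L$ be an integer with $1/\varepsilon\le L\le\varepsilon r(x)$. By Proposition~\ref{P:WQ}(a), $\int_x^{x+L}(|W|+|q|)\le C\sqrt\varepsilon$. So $P(t)=P(x)(e^{ik(t-x)}+O(\sqrt\varepsilon))$ on $[x,x+L]$. For $k,k_0\in K$ with $|k-k_0|\le\varepsilon/L$, it follows that
\[
\Bigl|\int_x^{x+L}e^{-ik_0t}\psi_k(t)\,dt\Bigr|\ge\tfrac14LR(x,k).
\]
The same holds for the sum over the integers in $(x,x+L]$.

With $L$ fixed, this gives the first claim. With $L=\lfloor\varepsilon r(x)\rfloor$, Bessel's inequality gives $\int_{K\cap\{|k-k_0|\le\varepsilon/L\}}R^2\,d\mu\le16/L$, and hence \eqref{E:local}. The $x$ for which $r(x)$ is too small for this argument form a bounded set, on which \eqref{E:local} is trivial.
\end{proof}

\begin{lemma}\label{L:R}
Let $k_1,\dots,k_m$ be distinct; in the discrete case, let $m=1$ and $k_1\ne\pi/2$. Then
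\begin{equation}\label{E:Rlower}
\sum_i\log R(x,k_i)^2\ge-\sqrt{m/2}\,D(x)-C\nu(x).
\end{equation}
In the discrete case, $\log R(x,\pi/2)^2\ge-D(x)-C\nu(x)$.
\end{lemma}

\begin{proof}
In the continuum, put $c(t)=\sum_i\cos2\theta(t,k_i)$. In the discrete case, put $c(t)=\cos2\theta(n+\frac12,k_1)$ for $n<t<n+1$. We claim that
\begin{equation}\label{E:Wc}
\sum_i\log R(x,k_i)=-\int_0^xWc+O(\nu(x)).
\end{equation}
In the continuum this follows from \eqref{E:pruefer} and \eqref{E:nu}.

In the discrete case, let $\sigma_n=\int_n^{n+1}(W^2+|Q|)$, which is bounded. On $(n,n+1)$ we have $W'=-Q$, so $W$ varies by at most $\sigma_n$ there. Also $\theta(t)=\theta(n+\frac12)+k(t-n-\frac12)+O(\sqrt{\sigma_n})$. Since $g\int_{-1/2}^{1/2}\cos2ks\,ds=1$,
\[
\int_n^{n+1}gW\cos2\theta=\int_n^{n+1}Wc+O(\sigma_n),
\]
which proves \eqref{E:Wc}.

Expand $c^2$, and apply \eqref{E:osc} or its version for sums with $f=1/r$. Using \eqref{E:nu}, we get
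\[
\int_0^x\frac{c^2}r=\frac m2D(x)+O(\nu(x)).
\]
In the excluded case $k_1=\pi/2$, we use $c^2\le1$ instead. Both claims now follow from Proposition~\ref{P:WQ}(b) and the Cauchy--Schwarz inequality.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:pp}{\rm(a)}]
Put $\beta=1/\sqrt{2m}$ and $A=A_m=(1+\beta)/(1-\beta)$. Suppose $y_n<\infty$, and let $L$ be finite with $8s_n\le L\le\ell_{n+1}$. We first show that for all $\lambda\ge1$,
\begin{equation}\label{E:L}
\log L\le(\beta+1/\lambda)\,D(y_n+L/2)+C\lambda(n+1).
\end{equation}
Let $J=[y_n+L/8,y_n+L/2]$. For eigenvalues $E(k_1),\dots,E(k_m)$, Lemma~\ref{L:local} provides a point of $J$ at which $\sum R(x,k_i)^2\le C/L$. Then \eqref{E:L} follows from \eqref{E:Rlower}.

It remains to treat the edges of the spectrum. After replacing $V$ by $-V$ if necessary, and interpolating linearly in the discrete case, we have a non-zero solution $\psi\in L^2$ of $\psi''=V\psi$. Put
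\[
f=\psi'-F\psi,\qquad \xi_1=\psi/\sqrt r,\qquad \xi_2=\sqrt r\,f,\qquad \Phi=F-r'/2r .
\]
Then $f'=p\psi-Ff$, and so
\[
\xi_1'=\Phi\xi_1+\xi_2/r,\qquad\xi_2'=-\Phi\xi_2+rp\,\xi_1 .
\]
Hence $N=(\xi_1^2+\lambda^2\xi_2^2)^{1/2}$ obeys $|N'|/N\le|\Phi|+1/(\lambda r)+\lambda r|p|$. Proposition~\ref{P:WQ}(c) and the Cauchy--Schwarz inequality give
\[
\log N(x)\ge-(2^{-1/2}+1/\lambda)D(x)-C\lambda\nu(x).
\]
On $J$, we have $(\psi f)'=f^2+p\psi^2$ with $|p|\le L^{-2}$. Integrating this against the square of a cutoff shows that the integral of $f^2$ over the middle third of $J$ is at most $CL^{-2}$. So $N\le C\lambda/L$ at some point of $J$. This proves \eqref{E:L} with $m=1$.

Now let $\lambda\ge\lambda_0=2/(1-\beta)$, and insert Proposition~\ref{P:count} into \eqref{E:L}. We find that $\ell_{n+1}$ is finite, and that either $\ell_{n+1}\le8s_n$ or
\[
\log\ell_{n+1}\le(A-1+C/\lambda)S_n+C\lambda(n+1).
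\]
Recall that $s_n\le y_n$ for $n\ge1$ and that $S_n$ is non-decreasing. By induction on $n$, with $\lambda$ fixed, $\log y_{n+1}$ obeys the same bound with a larger $C$. Taking $\lambda=\lambda_0(n+1)^2$ gives
\[
S_{n+1}\le A\bigl(1+C(n+1)^{-2}\bigr)S_n+C(n+1)^3-\log(1/\kappa_{n+1}).
\]
Divide by $A^{n+1}\prod_{i\le n+1}(1+Ci^{-2})$ and sum over $n$. Since $S_n\ge0$, the series $\sum A^{-n}\log(1/\kappa_n)$ converges.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:pp}{\rm(b)}]
By Lemma~\ref{L:R} and Proposition~\ref{P:count}, on the first half of $I_{n+1}$,
\[
R(x,\pi/2)^2\ge(x-y_n+s_n)^{-1}e^{-2S_n-C(n+1)}.
\]
As $R\in L^2$, each $\ell_{n+1}$ is finite and $\log(\ell_{n+1}/2s_n)\le e^{2S_n+C(n+1)}$.

Put $u_n=n+\log_+y_n$. Then $S_n\le Cu_n^2$, so $u_{n+1}\le\exp(Cu_n^2)$. Consequently $u_{n+1}^3\le\exp(u_n^3)$ for large $n$, and $\log^*u_n\le n+C$. Finally, $1/\kappa_n\le y_n\le e^{u_n}$.
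\end{proof}

\section{Absence of Singular Continuous Spectrum}\label{S:4}

In this section $\tau_1<\infty$. Let $\sigma_1\ge\sigma_2\ge\cdots$ be the decreasing rearrangement of the numbers $1/s_j$, $j\ge1$. Among any $2i-1$ of the $B_j$, there are $i$ disjoint ones. So \eqref{E:minmax} gives
\begin{equation}\label{E:rearr}
\sigma_{2i}\le\sigma_{2i-1}\le2\kappa_i .
\end{equation}
In particular $\int r^{-2}<\infty$, so $W\in L^2$ and $Q\in L^1$.

The following estimate is an analogue of the convergence in $L^2(d\mu)$ of reversed orthogonal polynomials on the unit circle; see \cite[\S2.4]{opuc}. It is essential that the right-hand side involves only the interval $[x,y]$.

\begin{prop}\label{P:flux}
For all $0\le x<y$,
\[
\int_K|R(y,k)-R(x,k)|^2\,d\mu(k)\le C\int_x^y\bigl(W^2+|Q|\bigr).
\]
\end{prop}

\begin{proof}
By \eqref{E:P}, $(e^{-ikx}P)'=-gW\,\overline{e^{ikx}P}+O(|q|R)$. By \eqref{E:local}, $R(x,\cdot)$ is bounded in $L^2(K,d\mu)$, uniformly in $x$. By duality, it therefore suffices to show that
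\[
G(x)=\int_Ke^{ikx}P(x,k)f(k)\,d\mu(k)
\]
obeys $\int|G|^2\le C$ for all unit vectors $f\in L^2(K,d\mu)$. We will recognize this integral as the flux of energy through a characteristic of the wave equation.

\emph{The continuum case.} Put $u(x,t)=\int e^{ikt}\psi_k(x)k^{-1}f(k)\,d\mu$ and $v=u_x-Wu$. Then $G(x)=(u_t+v)(x,x)$ and
\[
u_{tt}=v_x+Wv-qu .
\]
The functions $u$ and $v$ are bounded. The $L^2(dx)$ norms of $u$, $u_t$, $u_{tt}$ are bounded too. So is that of $v$, because $(\bar uv)_x=|v|^2+\bar uu_{tt}+q|u|^2$ and $q\in L^1$. Moreover,
\[
\partial_t\bigl(|u_t|^2+|v|^2+q|u|^2\bigr)=2\,\partial_x\Re(\bar u_tv).
\]
Integrate this over $0<x<t<L$ and use $u(0,t)=0$. The result is
\[
\int_0^L\bigl(|G(x)|^2+q|u(x,x)|^2\bigr)\,dx=\int_0^L\bigl(|u_t|^2+|v|^2+q|u|^2\bigr)(x,L)\,dx .
\]
Hence $\int_0^L|G|^2\le C$.

\emph{The discrete case.} For $0<s<1$,
\[
P(n+s)=\frac{e^{iks}}{\sin k}\bigl[\psi(n+1)-e^{-ik}\psi(n)\bigr]-\frac gk(W\psi)(n+s).
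\]
The last term contributes $O(|W|)$ to $G$. For each $s$ we absorb the bounded factor $e^{ik(2s-1)}/\sin k$ into $f$. It is then enough to prove $\sum|a(n,n)|^2\le C$, where
\[
u(n,t)=\int e^{ikt}\psi_k(n)f(k)\,d\mu,\qquad a(n,t)=u(n+1,t+1)-u(n,t).
\]
Put $b(n,t)=u(n,t+1)-u(n+1,t)$ and $w(n,t)=\Re\overline{u(n,t)}\,u(n,t+1)$. The eigenvalue equation says that
\[
a(n-1,t)-a(n,t-1)=b(n,t)-b(n-1,t-1)=-V(n)u(n,t).
\]
It follows that
\begin{multline*}
|a(n-1,t)|^2+|b(n,t)|^2+2V(n)w(n,t)\\
=|a(n,t-1)|^2+|b(n-1,t-1)|^2+2V(n)w(n,t-1).
\end{multline*}
Sum this over $1\le n<t\le L$. The terms left at $t=L$ are bounded, because $\|u(\cdot,t)\|_{\ell^2}=1$. Those left at $n=0$ telescope, because $a(0,t)=u(1,t+1)$ and $b(0,t)=-u(1,t)$. We obtain
\[
M+2\sum_{n<L}V(n)w(n,n)=O(1),\qquad M=\sum_{n=1}^{L-1}\bigl(|a(n,n)|^2+|a(n,n+1)|^2\bigr).
\]
With $W_n=\int_n^{n+1}W\in\ell^2$, the sequence $V(n)-W_n+W_{n-1}$ is summable. Also
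\[
|w(n+1,n+1)-w(n,n)|\le|a(n,n)|+|a(n,n+1)|.
\]
Summation by parts gives $M\le C+C\sqrt M$, so $M\le C$.
\end{proof}

Let $\Delta_J(k)$ be the increment of $\log R(\cdot,k)$ across a block $J$. By Proposition~\ref{P:WQ}(a), $\log R$ varies by at most $C$ on each block. The next lemma is an almost-orthogonality estimate of the kind introduced in \cite{kls} and used for singular continuous spectrum by Kiselev \cite{kis}.

\begin{lemma}\label{L:bessel}
Let $0<\lambda<1$ and let the points $k_i\in K$ be $\lambda$-separated. For any finite family $\F$ of blocks of length at least $\lambda^{-2}$,
\[
\sum_i\Bigl(\sum_{J\in\F}|\Delta_J(k_i)|\Bigr)^2\le C(\#\F)^2,
\]
with $C$ independent of $\lambda$.
\end{lemma}

\begin{proof}
By Minkowski's inequality, it suffices to treat one block $J$. There are at most $C/\lambda$ points. Since $\int_J(|W|+|q|)\le C$, \eqref{E:osc} shows that the functions $\cos2\theta(\cdot,k_i)$ have pairwise inner products $O(1/\lambda)$ in $L^2(J)$. Their Gram matrix thus has norm at most $|J|+C\lambda^{-2}\le C|J|$. By \eqref{E:pruefer},
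\[
\sum_i\Delta_J(k_i)^2\le C|J|\int_JW^2+C\lambda^{-1}|J|^{-2}\le C.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:sc}{\rm(a)}]
There are $c>0$ and infinitely many $n$ with
\[
\tau_{n+1}\le T:=\exp(-e^{cn}).
\]
We consider only large $n$ of this kind. By \eqref{E:minmax} and \eqref{E:rearr}, at most $n$ of the $\ell_j$ and at most $2n+1$ of the $2s_j$ are less than $1/T$. Moreover,
\begin{equation}\label{E:tail}
\sum_j\min\{1/s_j,T\}\le CnT .
\end{equation}

\emph{Step 1: a point where $D$ is small.} Let $N(\sigma)$ be the sum of $1+\log_+\ell_j$ over all $j$ with $\ell_j<e^\sigma$. On the range $e^{cn/4}\le\sigma\le e^{cn/2}$, we have $\int N(\sigma)\sigma^{-2}\,d\sigma\le2n$, while $\int\sigma^{-1}\,d\sigma=cn/4$. So $N(\sigma)\le8\sigma/c$ for some $\sigma$ in this range.

Put $\rho=e^\sigma/2$. Let $I_{i+1}$ be the first interval of length at least $2\rho$, and put $x=y_i+\rho$. Across $I_j$, the function $D$ increases by at most $C(1+\log_+\ell_j)$. Hence
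\[
r(x)=\rho,\qquad D(x)\le C\log\rho .
\]

\emph{Step 2: an interval where $\mu$ is spread out.} Suppose $\mu_{\rm sc}(K)>0$. For any $M$, we can find disjoint closed intervals $K_1,\dots,K_M\subset K$, each of positive $\mu_{\rm sc}$ measure. Let $\lambda<1$ be a lower bound for their separation.

Only finitely many blocks are shorter than $\lambda^{-2}$. If each $K_i$ contained a point with $R(x,k)<\rho^{-1/4}$, Lemma~\ref{L:bessel} would therefore give
\[
M\bigl(\tfrac14\log\rho-C_\lambda\bigr)^2\le C(\log\rho)^2,
\]
with $C$ independent of $M$ and $\lambda$. We fix $M$ so large that this fails for large $n$. Then on one of the intervals, say $K'$, we have $R(x,\cdot)\ge\rho^{-1/4}$. By \eqref{E:local},
\begin{equation}\label{E:spread}
\mu(K'\cap O)\le C\rho^{-1/2}\quad\text{for every interval $O$ of length $2/\rho$.}
\end{equation}

\emph{Step 3: the remaining blocks.} Call a block \emph{near} if it meets $\{r\le1/(10T)\}$. For $2\le t\le1/(10T)$, the set $\{r\le t\}$ is a union of at most $2n+1$ intervals $\{|x-y_j|\le t\}$. It meets at most $Cn\log t$ blocks. In particular, the blocks shorter than $\rho^2$ change $\log R$ by a total of at most $Cn\log\rho=o(\log(1/T))$.

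Let $\F$ consist of the other near blocks, so that $\#\F\le Cn\log(1/T)$. Put
\[
\Omega=\Bigl\{k\in K:\sum_{J\in\F}|\Delta_J(k)|>\tfrac1{10}\log(1/T)\Bigr\}.
\]
By Lemma~\ref{L:bessel}, a $\rho^{-1}$-separated subset of $\Omega$ has at most $Cn^2$ points. So \eqref{E:spread} gives $\mu(K'\cap\Omega)\le Cn^2\rho^{-1/2}$. For $k\in K\setminus\Omega$, the sum of $|\Delta_J(k)|$ over all near blocks is at most $\frac18\log(1/T)$.

Let $y$ lie beyond all near blocks. The rest of $[0,y]$ consists of at most $2n+1$ intervals. By Proposition~\ref{P:WQ}(a) and \eqref{E:tail}, the integral of $W^2+|Q|$ over them is at most $CnT$. We apply Proposition~\ref{P:flux} and Chebyshev's inequality. Outside a set of $\mu$-measure $Cn^2T^{1/2}$, the amplitude $R$ changes by at most $T^{1/4}$ across each of these intervals.

Let $k$ lie outside this set and outside $\Omega$. By induction, $R\ge2^{-i}T^{1/8}\ge2T^{1/4}$ at the end of the $i$th of these intervals, for $i\le2n+1$. We conclude that for all large $y$,
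\[
\mu\{k\in K':R(y,k)<T^{1/4}\}\le\varepsilon_n:=Cn^2(\rho^{-1/2}+T^{1/2}).
\]

\emph{Step 4: conclusion.} Let $O$ be a finite union of intervals. Apply \eqref{E:local} at $y$ and let $y\to\infty$. This gives $\mu(K'\cap O)\le\varepsilon_n+CT^{-1/2}|O|$. Every compact Lebesgue null subset of $K'$ thus has $\mu$-measure at most $\varepsilon_n$, and so $\mu_{\rm sc}(K')\le\varepsilon_n$. But $\varepsilon_n\to0$, and $K'$ is one of the fixed intervals $K_1,\dots,K_M$. This is a contradiction.
\end{proof}

\section{Examples With Embedded Eigenvalues}\label{S:5}

From now on, put $e_j=2^{-j}\min\{t_j,1\}$. Each of our hypotheses on $(t_j)$ is inherited by $(e_j)$. If $\kappa_i\le e_i$ for all $i\ge j$, then $\tau_j\le t_j$. We use the Pr\"ufer variables of Section~\ref{S:3}, formed with the $W$ and $Q$ that we construct.

Let $b_0\le b_1\le\cdots$ and $0=x_0<x_1<\cdots$ satisfy
\begin{equation}\label{E:spacing}
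b_j\ge2^jb_0,\qquad x_{j+1}\ge10(x_j+b_{j+1}).
\end{equation}
Define
\[
\rho(x)=\min_{j\ge0}\bigl(b_j+|x-x_j|\bigr),\qquad w=\frac1{2\rho}-\rho^{-3/2},\qquad\Sigma_j=\sum_{i=1}^j\log\frac{x_i}{b_i}.
\]
Then $\rho^{-3/2}\in L^1$. The maximum of $\rho$ on $[x_j,x_{j+1}]$ is at least $0.45\,x_{j+1}$. Direct integration therefore gives
\begin{equation}\label{E:gain}
2\int_0^xw\ge2\Sigma_j+\log(x-x_j+b_j)-2j-C\qquad(x_j\le x\le x_{j+1}).
\end{equation}

The next lemma shows that an oscillating $W$ of mean square $w^2$ costs only one bound state for each $x_j$.

\begin{lemma}\label{L:onebound}
Let $V=W'+\sum_{j\ge1}Q_j$, where $Q_j$ is a positive measure of mass $2/b_j$ on $[x_j,x_j+1]$ and $W=O(\rho^{-1})$. Suppose there are Lipschitz functions $Y_1,Y_2=O(\rho^{-2})$ with
\[
W^2-w^2=Y_1'+O(\rho^{-3}),\qquad W/\rho=Y_2'+O(\rho^{-3}).
\]
If $b_0$ is large enough, then $\hh_+\ge0$ and $\kappa_j\le C_*/b_j$ for all $j$. The size of $b_0$ and the constant $C_*$ depend only on the implied constants.
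\end{lemma}

\begin{proof}
Put $F_\pm=\pm W+\rho'/2\rho-Y_1\mp\rho'Y_2$. Away from the corners of $\rho$,
\[
F_\pm'+F_\pm^2=\pm W'-\frac1{4\rho^2}+w^2+O(\rho^{-3})\le\pm W'.
\]
The corners add point masses $\pm\rho^{-1}+O(\rho^{-2})$, which are negative at the maxima of $\rho$. So for real $\varphi$ and $G=\varphi'-F_\pm\varphi$,
\[
\hh_\pm[\varphi]\ge\|G\|^2-\sum_j\Bigl(\frac3{2b_j}\varphi(x_j)^2\mp\int\varphi^2Q_j\Bigr).
\]
Let $\|\cdot\|_j$ be the norm of $L^2(x_j,x_j+b_j)$. On this interval $|F_\pm|\le C/b_j$. Solving $\varphi'=F_\pm\varphi+G$ gives
\[
\frac3{2b_j}\varphi(x_j)^2-\frac C{b_j}\|G\|_j^2\le\int\varphi^2Q_j\le\frac3{b_j}\varphi(x_j)^2+\frac C{b_j}\|G\|_j^2 .
\]
Hence $\hh_+\ge0$ and $\hh_-[\varphi]\ge\frac12\|G\|^2-\sum5b_j^{-1}\varphi(x_j)^2$.

The same equation gives $\varphi(x_j)^2\le C\varphi(x)^2+C(x-x_j)\|G\|_j^2$. Averaging over a small fixed fraction of the interval yields
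\[
5b_j^{-1}\varphi(x_j)^2\le\tfrac12\|G\|_j^2+Cb_j^{-2}\|\varphi\|_j^2 .
\]
Thus $\hh_-\ge-Cb_j^{-2}$ on functions that vanish at $x_1,\dots,x_{j-1}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:pp}{\rm(c)}]
Let $k_1^2,\dots,k_m^2$ be the given numbers, $\beta=1/\sqrt{2m}$, and $A=A_m$. We couple the potential to the Pr\"ufer angles, as in \cite[\S3]{denk}. Take $Q=\sum2b_j^{-1}\chi_{[x_j,x_j+1]}$ and
\[
W=\sqrt{2/m}\;w\sum_i\cos2\theta_i .
\]
Here the $\theta_i$ solve the closed system obtained by inserting this $W$ into the angle equations \eqref{E:pruefer} for $k_1,\dots,k_m$, with $\theta_i(0)=0$. Then $\theta_i'=k_i+O(1/\rho)$, and $V=W'+Q$ is bounded.

Both $W^2-w^2$ and $W/\rho$ are linear combinations of terms $f\cos\Phi$, where $f$ is $w^2$ or $w/\rho$, and $\Phi'=\omega+O(1/\rho)$ with $\omega\ne0$. The corresponding combinations of $f\sin\Phi/\omega$ serve as $Y_1$ and $Y_2$. So Lemma~\ref{L:onebound} applies. We take $b_j=\max\{2^jb_0,C_*/e_j\}$, which gives $\kappa_j\le e_j$ and $\sum A^{-j}\log b_j<\infty$.

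By \eqref{E:pruefer} and \eqref{E:osc}, $\log R(x,k_i)=-\beta\int_0^xw+O(1)$. Hence \eqref{E:gain} gives
\begin{equation}\label{E:norm}
\int_{x_j}^{x_{j+1}}R(x,k_i)^2\,dx\le C\exp\bigl((1-\beta)\log x_{j+1}-2\beta\Sigma_j+2j\bigr).
\end{equation}
It remains to choose the $x_j$. With $c=3/(1-\beta)$ and $\Lambda$ large, put
\[
\Sigma_j^*=\Lambda A^j+\sum_{i>j}A^{j-i}(\log b_i+ci),\qquad\log x_j=(A-1)\Sigma_{j-1}^*-cj\quad(j\geq1).
\]
Then $\log x_j=(A-1)A^{j-1}(\Lambda+O(1))$ and $\log b_j=O(A^j)$, so \eqref{E:spacing} holds for large $\Lambda$. Also $\Sigma_j^*-\Sigma_{j-1}^*=\log(x_j/b_j)$, so $\Sigma_j=\Sigma_j^*-\Sigma_0^*$. As $(1-\beta)(A-1)=2\beta$, the right-hand side of \eqref{E:norm} is $O(e^{-j})$. Each $k_i^2$ is therefore an eigenvalue.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:disc}{\rm(b)}]
Take $W=(-1)^nw(n)$ on $(n,n+1)$ and $Q_j=2b_j^{-1}\delta_{x_j}$, with integer $x_j$. Lemma~\ref{L:onebound} applies with $Y_1=0$ and $Y_2=(w/\rho)\int_0^x(-1)^{\lfloor t\rfloor}dt$. For $j\geq1$ let
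\[
b_j=x_j^{1/2},\qquad x_{j+1}=\lceil e^{b_j}\rceil,
\]
with $x_1$ large. Then \eqref{E:spacing} holds and $b_{j+1}^{1/2}\ge\exp(b_j^{1/2})$. Since $\log^*(C_*/e_{j+1})\le j+C$, we have $\kappa_j\le C_*/b_j\le e_{j+1}$ for all $j$ once $x_1$ is large enough.

The sequence $V(n)-2(-1)^nw(n)$ is summable. So, up to a summable error, the two-step transfer matrices of $h_V$ at energy zero equal
\[
-\begin{pmatrix}1&2w(2n)\\2w(2n)&1\end{pmatrix}.
\]
These have constant eigenvectors, and $w\geq0$. By the discrete Levinson theorem (\cite{bl}; see also \cite[\S5]{rem}), there is a non-zero solution that is $O(\prod_{2i\le n}(1-2w(2i)))$. Thus $\psi(n)^2\le C\exp(-2\int_0^nw)$. By \eqref{E:gain},
\[
\sum_{x_j\le n<x_{j+1}}\psi(n)^2\le Ce^{2j-2\Sigma_j}\log x_{j+1}\le Ce^{2j}x_j^{-1/2},
\]
so $\psi\in\ell^2$.

If $\psi(1)=0$, delete the first site. Otherwise, change $V(1)$ to $-\psi(2)/\psi(1)$. In either case zero becomes an eigenvalue. Deleting a site does not increase any $\kappa_j$. Changing $V(1)$ is a rank-one perturbation that lowers only one of $2\pm h_V$. So in both cases $\kappa_j\le e_j$ for $j\ge2$.
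\end{proof}

\section{Examples With Singular Continuous Spectrum}\label{S:6}

We now prove Theorem~\ref{T:sc}(b). Following the strategy of Kiselev \cite{kis}, we split eigenvalues repeatedly while retaining most of their spectral weight. The splitting mechanism here is different, since it must create very few bound states. The hypothesis says that
\begin{equation}\label{E:N}
N(B):=\#\{j:e_j>1/B\}\quad\text{obeys}\quad N(B)/\log\log B\to\infty .
\end{equation}

Take $K=[\frac12,1]$, $Q=0$, and $W(x)=c_n\zeta(x-n)$ on $(n,n+1)$, with $c_0=0$. In the discrete case $\zeta\equiv1$. In the continuum, $\zeta\in C_c^\infty(0,1)$ is non-zero, symmetric about $\frac12$, and obeys $0\le\zeta\le1$. For $k\in K$, \eqref{E:pruefer} gives
\begin{equation}\label{E:rec}
\begin{aligned}
\log R(n+1)-\log R(n)&=-\alpha(k)c_n\cos(2\theta(n)+k)+O(c_n^2),\\
\theta(n+1)-\theta(n)&=k+O(c_n),
\end{aligned}
\end{equation}
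where $\alpha(k)=g\int_0^1\zeta(t)\cos k(2t-1)\,dt$ is smooth and positive. The difference $\Delta$ of the angles at $k$ and $k'$ obeys
\begin{equation}\label{E:Delta}
|\Delta'|\le C|k-k'|+C|W|\,|\sin\Delta| .
\end{equation}

Fix a small $a>0$. A \emph{mirror} at $X$, of width $b\ge1$ and length $L$, tuned to $k_*\in K$, is the choice
\[
c_n=\frac{a\cos(2\theta(n,k_*)+k_*)}{n-X+b},\qquad X\le n<X+L .
\]
Our potentials consist of disjoint mirrors, with $c_n=0$ elsewhere.

\begin{lemma}\label{L:mirror}
For $X\le n\le X+L$, put $\sigma_n=a\alpha(k_*)\log(1+(n-X)/b)$.
\begin{itemize}
\item[(a)] $\log R(n,k_*)^2=\log R(X,k_*)^2-\sigma_n+O(1/b)$. Transfer matrices at $k_*$ between points of the mirror have norm at most $C\exp(\frac34\sigma_{X+L})$.
\item[(b)] For $k\in K\setminus\{k_*\}$ and any solution, $\log R$ varies by $O(1/(b|k-k_*|))$ on the mirror.
\item[(c)] Suppose $L\le b^2$, $|k-k_*|\le b^{-3}$, and $\theta(X,k)\equiv\theta(X,k_*)$ mod $\pi$. Then $\log R(n,k)^2=\log R(X,k)^2-\sigma_n+O(1)$.
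\end{itemize}
\end{lemma}

\begin{proof}
Parts (a) and (b) follow from \eqref{E:rec} and the version of \eqref{E:osc} for sums. For the transfer matrices, use $|\cos|\le\frac12+\frac12\cos^2$ to bound $\sum|c_n|$.

In (c), \eqref{E:Delta} and Gronwall's inequality keep $\Delta$ within $Cb^{-1}(2b)^{Ca}\le Cb^{-1/2}$ of $\pi\Z$, provided $a$ is small. Since $\sum|c_n|\le C\log2b$, the claim follows from (a) and \eqref{E:rec}.
\end{proof}

\begin{lemma}\label{L:mirrorcount}
Let $M(B)$ be the number of mirrors of width at most $B$. Then at most $2M(B)$ of the $\kappa_j$ exceed $1/B$.
\end{lemma}

\begin{proof}
We have $\hh_\pm[\varphi]\ge\frac12\int\varphi'^2-2\int W^2\varphi^2$. On a mirror, $|W|\le2a/t$ with $t=x-X+b$. With integrals over the mirror, Hardy's inequality reads
\[
\int\varphi^2/t^2\le4\int\varphi'^2+2\varphi(X)^2/b .
\]
The left-hand side is also at most $6\int\varphi'^2+4b^{-2}\int\varphi^2$. This is trivial if $L<b$, and otherwise follows by estimating $\varphi(X)^2$ on $[X,X+b]$. For small $a$, we get $\hh_\pm\ge-B^{-2}$ on functions that vanish at the start of every mirror of width at most $B$.
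\end{proof}

In particular, $\kappa_j\le e_j$ for all $j$ if $2M(B)\le N(B)$ for all $B$. Call a potential \emph{admissible} if this holds and, in addition, $M(B)=O(\log\log B)$ and $\int_0^x|W|=O(\log x)$.

\begin{lemma}\label{L:sustain}
Fix $m$ and $c\in(0,1)$, and let $Z$ be a large integer. Suppose the $c_n$ are given for $n<Z$, and $\K\subset K$ is a $Z^{-1}$-separated set of at most $m$ points. Then we can continue the potential by mirrors of width at least $Z$ so that
\[
\int_Z^\infty R(x,k)^2\,dx\le CZ^{1+c/2}R(Z,k)^2\qquad(k\in\K).
\]
At most $C\log\log B$ of the new mirrors have width $\le B$, and $\int_Z^x|W|\le C\log x$. The constants depend only on $m$ and $c$.
\end{lemma}

\begin{proof}
Starting at $Z$, place consecutive mirrors of width $Z^{1+c/4}$ and length $\lfloor Z^{1+c/2}\rfloor$. Tune a fixed large number of them to each $k\in\K$. By Lemma~\ref{L:mirror}(a),(b), $R(x,k)\le CR(Z,k)$ throughout, and at the end $R(x,k)^2\le Z^{-3}R(Z,k)^2$. Put $c_n=0$ up to $Z^2$, and repeat with $Z^2,Z^4,\dots$ in place of $Z$.
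\end{proof}

\begin{prop}\label{P:split}
Let $V$ be admissible, and let $\K\subset(\frac12,1)$ be a finite set of atoms of $\mu$. Let $k_0\in\K$ and $\varepsilon>0$. There is an admissible potential, equal to $V$ on as long an initial interval as we wish, whose spectral measure $\tilde\mu$ has the following properties. The points of $\K\setminus\{k_0\}$ remain atoms, and their masses change by less than $\varepsilon$. There is a further finite set $\K'\subset(\frac12,1)$ of atoms, each of mass less than $\varepsilon$, with $\tilde\mu(\K')>\mu(\{k_0\})-\varepsilon$.
\end{prop}

\begin{proof}
Since $W\to0$, we have $R(\cdot,k)\in L^2$ for $k\in\K$, as in Lemma~\ref{L:local}. Let $Y\to\infty$ along integers with $Y\sum_\K R(Y,k)^2\to0$, and keep $c_n$ for $n<Y$. A mirror that is cut short is still a mirror. No constant below depends on $Y$. For $k\in K$, transfer matrices within $[0,Y]$ have norm at most $Y^{C_0}$. We write $\|\cdot\|_x$ for the $L^2$ or $\ell^2$ norm over $(0,x]$.

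\emph{Step 1: isolating $k_0$.} In $[Y,2Y]$ place mirrors of width $Y^{1/4}$ and length $\lfloor Y^{1/2}\rfloor$. Tune $n_0$ of them to $k_0$ and $n_1$ to each other point of $\K$. By Lemma~\ref{L:mirror}, $\|\psi_k\|_{2Y}^2\to1/\mu(\{k\})$ for $k\in\K$.

Put $\Sigma=n_0a\alpha(k_0)/4$. Then $R(2Y,k_0)^2\le Y^{-\Sigma}$, and transfer matrices at $k_0$ within $[0,2Y]$ have norm at most $CY^{C_0+3\Sigma/4}$. Choose $n_0$ so that $\Sigma\ge4(C_0+3)$, and put
\[
\lambda=Y^{-C_0-2-3\Sigma/4},\qquad O=[k_0-\lambda,k_0+\lambda].
\]
Then $R(2Y,k_0)^2\le\lambda/Y$. Variation of constants gives
\begin{equation}\label{E:close}
\|\psi_k-\psi_{k_0}\|_{2Y}=O(1/Y)\qquad(k\in O).
\end{equation}
By Lemma~\ref{L:mirror}(b), $R(2Y,k)^2\ge Y^{-C_1}$ on $O$ for large $Y$, with $C_1$ independent of $n_1$. Choose $n_1$ so that $R(2Y,k)^2\le Y^{-3C_1}$ for $k\in\K\setminus\{k_0\}$.

Let $k_1$ minimize $R(2Y,\cdot)$ on $O$, and put $\gamma=R(2Y,k_1)^2$. Thus $Y^{-C_1}\le\gamma\le\lambda/Y$. Green's formula and \eqref{E:close} give
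\[
|k_1-k_0|\le CR(2Y,k_0)R(2Y,k_1)\le C\lambda/Y .
\]

\emph{Step 2: the new eigenvalues.} Fix a small $\eta>0$. Put $X=\lceil1/(\eta\gamma)\rceil$, and $c_n=0$ for $2Y\le n<X$. Define
\[
\K'=\{k:|k-k_1|\le\gamma/\eta,\ \psi_k(X)=0\}\subset O,\qquad\omega_k=\|\psi_k\|_X^{-2}.
\]
These points correspond to Dirichlet eigenvalues on $(0,X)$. We establish four facts about them. The constants called $C$ do not depend on $\eta$.

First, the weights are small. Indeed $\|\psi_k\|_X^2\ge XR(X,k)^2/C\ge1/(C\eta)$, so $\omega_k\le C\eta$.

Second, their sum is almost $\mu(\{k_0\})$. Let $f=\chi\psi_{k_1}$, where $\chi$ equals one on $[0,2Y]$ and falls smoothly to zero over a length $\eta/\gamma$. Applying the operator minus $E(k_1)$ to $f$ gives a function of norm at most $C\gamma/\sqrt\eta$. By the spectral theorem on $(0,X)$, $f$ is within $C\sqrt\eta$ of the span of $\{\psi_k:k\in\K'\}$. By \eqref{E:close}, so is the restriction $f_0$ of $\psi_{k_0}$ to $(0,2Y]$. Again by \eqref{E:close}, $\langle f_0,\psi_k\rangle=\|f_0\|^2+o(1)$. Hence
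\[
\bigl(\|f_0\|^4+o(1)\bigr)\sum_{\K'}\omega_k\ge\|f_0\|^2-C\eta,
\]
and so $\sum\omega_k\ge\mu(\{k_0\})-C\eta$ for large $Y$.

Third, $\#\K'$ is bounded independently of $Y$. Let $\Delta$ be the difference of the angles at $k_1\pm\gamma/\eta$. By oscillation theory, $\#\K'\le2+|\Delta(X)|/\pi$. On $[2Y,X]$, the function $\Delta$ changes by at most $C\eta^{-2}$. On $[0,2Y]$, we use \eqref{E:Delta} with $|k-k'|\le Y^{-2}$. By Gronwall's inequality, $\Delta$ can pass from one multiple of $\pi$ to the next only over an interval on which $\int|W|\ge C^{-1}\log Y$. This can happen only a bounded number of times.

Fourth, $\K'$ is $X^{-1}$-separated. On $[2Y,X]$ we have $\psi_k(x)=\pm R(X,k)\sin k(X-x)$. Suppose $0<|k-k'|\le1/X$. Then this interval contributes at least $\gamma X/5\ge1/(5\eta)$ in modulus to $\langle\psi_k,\psi_{k'}\rangle$, while $[0,2Y]$ contributes at most $C$. For small $\eta$, this contradicts orthogonality.

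\emph{Step 3: continuation.} Place a mirror at $X$ of width $X^{1/4}$ and length $L=\lfloor X^{1/2}\rfloor$, tuned to a point of $\K'$. Put $Z=X+L$. Lemma~\ref{L:mirror}(c) applies to all of $\K'$. So for an absolute constant $c\in(0,1)$,
\[
R(Z,k)^2\le X^{-c}R(X,k)^2\le CX^{-1-c}\|\psi_k\|_X^2\qquad(k\in\K').
\]
For $k\in\K\setminus\{k_0\}$, Lemma~\ref{L:mirror}(b) gives $R(x,k)^2=O(Y^{-3C_1})=O(X^{-3})$ on $[2Y,Z]$.

Now continue by Lemma~\ref{L:sustain}, applied to $\K'\cup(\K\setminus\{k_0\})$. For $k\in\K'$ we get $\tilde\mu(\{k\})=(1+o(1))\omega_k$. For the other points, $\tilde\mu(\{k\})\to\mu(\{k\})$. This gives the claims about masses, once $\eta$ is small and $Y$ is large.

Finally, all new mirrors have width at least $Y^{1/4}$. At most $C_\eta\log\log B$ of them have width $\le B$, with $C_\eta$ independent of $Y$, and the new part of $\int_0^x|W|$ is $O(\log x)$. By \eqref{E:N}, the new potential is admissible for large $Y$.
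\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:sc}{\rm(b)}]
Start with $c_n=0$ for $n<Z$, and apply Lemma~\ref{L:sustain} to $\K=\{\frac34\}$. For large $Z$, this gives an admissible potential with an atom of some mass $m_0>0$.

By applying Proposition~\ref{P:split} to each atom in turn, we obtain admissible potentials $V_l$ and finite sets $\K_l$, $l\geq1$. The points of $\K_l$ are atoms of $\mu_l$, each of mass less than $2^{-l}$, with total mass more than $m_0/2$. We may require $V_{l+1}=V_l$ on $[0,Y_l]$, where $Y_l$ is chosen after $V_l$ and increases to infinity.

Let $O_l$ be a union of open intervals around the points of $\K_l$. Choose them so that $|O_l|<2^{-l}$ and the closure of each has $\mu_l$-measure less than $2^{-l}$. For uniformly bounded potentials, local convergence implies vague convergence of the spectral measures. So if each $Y_l$ is large enough, the limit potential $V$ has $\mu(O_l)>m_0/2$, and each interval of $O_l$ has $\mu$-measure less than $2^{-l}$.

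The set $\limsup O_l$ is Lebesgue null, contains no atom of $\mu$, and has $\mu$-measure at least $m_0/2$. Hence $\mu_{\rm sc}\ne0$. The bound $2M(B)\le N(B)$ passes to the limit, so $\kappa_j\le e_j$ by Lemma~\ref{L:mirrorcount}.
\end{proof}

\begin{thebibliography}{99}

\bibitem{bl} Z.~Benzaid and D.~A.~Lutz, Asymptotic representation of solutions of perturbed systems of linear difference equations, \textit{Stud. Appl. Math.} \textbf{77} (1987), 195--221.

\bibitem{dk} D.~Damanik and R.~Killip, Half-line Schr\"odinger operators with no bound states, \textit{Acta Math.} \textbf{193} (2004), 31--72.

\bibitem{dks} D.~Damanik, R.~Killip, and B.~Simon, Schr\"odinger operators with few bound states, \textit{Commun. Math. Phys.} \textbf{258} (2005), 741--750.

\bibitem{dr} D.~Damanik and C.~Remling, Schr\"odinger operators with many bound states, \textit{Duke Math. J.} \textbf{136} (2007), 51--80.

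\bibitem{denk} S.~A.~Denisov and A.~Kiselev, Spectral properties of Schr\"odinger operators with decaying potentials, arXiv:math/0509668.

\bibitem{ks} R.~Killip and B.~Simon, Sum rules for Jacobi matrices and their applications to spectral theory, \textit{Ann. of Math.} \textbf{158} (2003), 253--321.

\bibitem{kis} A.~Kiselev, Imbedded singular continuous spectrum for Schr\"odinger operators, \textit{J. Amer. Math. Soc.} \textbf{18} (2005), 571--603.

\bibitem{kls} A.~Kiselev, Y.~Last, and B.~Simon, Modified Pr\"ufer and EFGP transforms and the spectral analysis of one-dimensional Schr\"odinger operators, \textit{Commun. Math. Phys.} \textbf{194} (1998), 1--45.

\bibitem{rem} C.~Remling, Discrete and embedded eigenvalues for one-dimensional Schr\"odinger operators, \textit{Commun. Math. Phys.} \textbf{271} (2007), 275--287.

\bibitem{opuc} B.~Simon, \textit{Orthogonal Polynomials on the Unit Circle, Parts 1 and 2}, American Mathematical Society, Providence, 2005.

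\end{thebibliography}

\end{document}
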